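\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=*,itemsep=.3em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}

\title{Maximal Intersecting Families of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A family of $k$-element sets is \emph{maximal intersecting} if its members
pairwise meet and no further $k$-element set meets them all. Let $m(k)$ be
the least size of such a family. We prove that
\[ m(k)=O(k), \]
as conjectured by Kahn in 1994. This determines the order of magnitude of
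$m(k)$, a problem which goes back to Meyer and to Erd\H os and Lov\'asz.
The best earlier upper bounds known to us are $k^5$ in general and
$(\frac12+o(1))k^2$ for special values of $k$.
\end{abstract}

\section{Introduction}

An intersecting family of $k$-element sets is an independent set in a
Kneser graph. The largest such families are well understood. In this paper
we ask how small an intersecting family can be if it admits no extension.

\textbf{Maximal intersecting families.} A \emph{cover} of a family of sets
is a set which meets every member. An intersecting family of $k$-element
subsets of an infinite set is \emph{maximal} if it contains all of its
$k$-element covers. Let $m(k)$ denote the least size of such a family. The
study of $m(k)$ was begun by Meyer~\cite{Meyer} and by Erd\H os and
Lov\'asz~\cite{EL}. A projective plane of order $k-1$ shows
$m(k)\le k^2-k+1$. F\"uredi~\cite{Furedi} obtained $m(k)\le 3k^2/4$ for
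infinitely many $k$, and Boros, F\"uredi and Kahn~\cite{BFK} improved this
to $k^2/2+O(k)$, again for infinitely many $k$. For general $k$,
Blokhuis~\cite{Blokhuis} proved $m(k)\le k^5$. We know of no earlier
subquadratic bound. In the other direction, Dow, Drake, F\"uredi and
Larson~\cite{DDFL} showed that $m(k)\ge3k$ for $k\ge4$.

A finite maximal intersecting family has no cover with fewer than $k$
points. Erd\H os and Lov\'asz asked how few sets are needed for this weaker
property. Kahn~\cite{Kahn} showed that $O(k)$ suffice, and proposed that the
same is true for maximality:

\begin{conjecture}[Kahn]
$m(k)=O(k)$.
\end{conjecture}

Our main theorem confirms this conjecture.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that $m(k)\le Ck$ for every $k\ge1$.
\end{theorem}

Thus $m(k)=\Theta(k)$. The family in the theorem uses at most $Ck^2$
points, so we also obtain the following.

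\begin{corollary}
If $n\ge Ck^2$, then the Kneser graph on the $k$-element subsets of
$\{1,\dots,n\}$ has a maximal independent set of size at most $Ck$.
\end{corollary}

\textbf{Small maximal independent sets.} Our motivation is the work of
Schillewaert and Verstra\"ete~\cite{SV}, which in $d$-regular $N$-vertex
graphs with small codegrees gives maximal independent sets of size about
$N(\log d)/d$. They select vertices only from an eligible class, but keep
the ineligible vertices in the system and show that these are dominated as
well. They stop when so few undominated vertices remain that any completion
will do. Our argument in the Kneser graph has a similar outline. We select only sets of a
few prescribed shapes, and show that they dominate all but $O(k)$ sets of
any shape.

The Kneser graph has large codegrees, so the theorem of~\cite{SV} does not
apply, and for $n=k^2$ its formula would give order $k\log k$. To remove the
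logarithm we use a largely
explicit construction. From Kahn~\cite{Kahn} we take the idea of blowing up
a fixed projective plane by transversal designs, with expanders preventing
a cover from mixing different parts of the plane. Transversal designs
typically have exponentially many transversals, and the main new task is to
eliminate the resulting covers with only $O(k)$ further sets. For this we
use the fact that simple plane sets are determined by a few projections, an
idea which goes back at least to R\'enyi~\cite{Renyi}.

\textbf{Organization.} Section~\ref{sec:tools} contains the completion step
and two standard tools. The construction is given in
Section~\ref{sec:construction}, and its random part is analyzed in
Section~\ref{sec:random}. Section~\ref{sec:covers} describes the small
covers of the resulting family, and Section~\ref{sec:complete} completes
the proof of Theorem~\ref{thm:main}.

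\section{Preliminary tools}\label{sec:tools}

\subsection{Maximal completion}

\begin{lemma}\label{lem:completion}
Let $1\le q<k$. Let $\HH$ be a finite intersecting family of $k$-element
sets, and let $\cS$ be the family of its covers of size $k-q$. Suppose that
\begin{enumerate}
\item $\HH$ has no cover of size less than $k-q$, and $|\cS|\le N$;
\item $\HH\cup\cS$ has no cover of size less than $k$, and at most $N$
covers of size $k$.
\end{enumerate}
Then $m(k)\le(4^q+1)N$.
\end{lemma}

\begin{proof}
Let $Q$ be a set of $2q-1$ new points. Add to $\HH$ all sets $S\cup Q'$
with $S\in\cS$ and $Q'\in\binom Qq$. The resulting family is intersecting.
Let $T$ be a $k$-element cover of it. If $|T\cap Q|\ge q$, then
$T\setminus Q\in\cS$ by (1). Otherwise $T$ misses some $Q'$, and so $T$
covers $\HH\cup\cS$. There are therefore at most $(4^q+1)N$ choices for
$T$. Any maximal extension of the family consists of such sets $T$.
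\end{proof}

\subsection{Expansion and sampling}

\begin{proposition}\label{prop:expander}
For every $\eta>0$ there is $\Delta\ge3$ such that every sufficiently large
finite set $V$ carries a $\Delta$-regular graph with the following
property. Each $C\subseteq V$ with $|C|\le(1-\eta)|V|$ contains the
neighborhoods of at most $\eta^2|C|$ vertices.
\end{proposition}

\begin{proof}
For large even $\Delta$, Friedman's theorem~\cite{Friedman} gives a
$\Delta$-regular graph on $V$ whose nontrivial eigenvalues have absolute
value at most $3\sqrt\Delta\le\eta^2\Delta$. If $N(W)\subseteq C$, the
expander mixing lemma gives $|W|\le(1-\eta)|W|+\eta^2\sqrt{|W||C|}$.
\end{proof}

The next proposition is a case of Hoeffding's comparison of sampling with
and without replacement~\cite[Theorem 4]{Hoeffding}.

\begin{proposition}\label{prop:hoeffding}
Let $U\subseteq R$, and let $W$ be a uniformly random subset of $R$ of size
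$\phi|R|$. Then, for $0<z\le1$,
$\mathbb E(z^{|U\setminus W|})\le(1-(1-z)(1-\phi))^{|U|}$.
\end{proposition}

\section{The construction}\label{sec:construction}

Each member of $\HH$ will consist of one line from each of $K+1$ grids,
together with $J$ further points. Here $K$ and $J$ are constants. Some of
the further points, called probes, record which lines are used. We arrange
for $\cS$ to contain sets, produced by gadgets, which force a cover with a
given probe to contain the corresponding line. Other members of $\cS$,
called sentinels, force a cover to spend $J$ points outside its $K+1$ grids.

\subsection{Parameters}

Let $\epsilon>0$ be a small absolute constant, and let $K$ be a power of
$4$ which is large in terms of $\epsilon$. Put
\[ h=K^{1/2},\qquad D=K^{3/2},\qquad \eta=K^{-20}. \]
We assume that $k$ is large in terms of $K$. Constants implied by
$O(\cdot)$ are independent of $\epsilon$, $K$ and $k$. Those implied by
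$O_K(\cdot)$ may depend on $K$.

Choose $J\in\{K^6,K^6+1\}$ with $k-J$ odd, and put $q=J+1$. Modulo each odd
prime less than $K$, there is a nonzero residue $p$ with
$Kp\not\equiv k-J$. By the prime number theorem for arithmetic
progressions, there is therefore a prime $p\sim k/(K+1)$ such that
\[ p'=k-J-Kp \]
is at least $p$ and has no prime factor up to $K$. Then $p'\sim p$. We put
$L=\lceil0.3p\rceil$.

\subsection{Grids, cells and tokens}

The points of $\mathrm{PG}(2,K)$ are called \emph{sites}. Fix a line
$x_\infty$. Its sites are \emph{infinite}, and the others are
\emph{finite}. The other $K^2+K$ lines are called \emph{groups}. A
\emph{flag} is a pair $(x,\ell)$ with $x$ a group and $\ell\in x$. Let
$n_\ell=p$ for finite $\ell$ and $n_\ell=p'$ for infinite $\ell$. Each site
has its own \emph{grid}, a copy of $\mathbb Z_{n_\ell}^2$. The sum
$\sum_{\ell\in x}n_\ell$ equals $k-J$ for every group $x$, and is at least
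$k-J$ for $x=x_\infty$.

\textbf{Cells.} By Hall's theorem we may choose one finite site on each
group so that no site is chosen more than twice. These flags are
\emph{flexible}, and all others are \emph{rigid}. At each site, give the
rigid flags distinct slopes. At an infinite site we use $1,\dots,K$. At a
finite site we use $\infty$ and some of $1,\dots,K$. The \emph{cells} of a
rigid flag are the $n_\ell$ lines of the grid with its slope. The cells of
a flexible flag are the lines
\[ Y=cX-c^2,\qquad K<c<p. \]
We regard cells of different flags as different objects.

Any two cells of different flags at one site meet, and so do any two cells
of a flexible flag. A grid point lies on exactly one cell of each rigid flag
at its site, and on at most two cells of each flexible flag. At a finite
site, each horizontal line meets each cell exactly once.

\textbf{Tokens.} Each group owns $hp$ \emph{heavy tokens} and $hp$
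\emph{light tokens}. Tokens are labels, not points. For each flag
$(x,\ell)$ we take a bipartite graph between the tokens of $x$ and the
cells of the flag, with the following properties.
\begin{enumerate}[label=\textup{(E\arabic*)}]
\item A set $C$ of at most a proportion $1-\eta$ of the cells contains the
neighborhoods of at most $\eta|C|$ tokens.
\item If $A$ is a set of at most $hp/2$ heavy tokens, then at most
$\eta|A|$ cells have all their heavy neighbors in $A$.
\item The cells are colored with at least three and at most $O_K(1)$
colors, and every token has exactly one neighbor of each color.
\end{enumerate}
To obtain it, put the graph of Proposition~\ref{prop:expander} on the
cells. Distribute the heavy tokens, and also the light tokens, as evenly as
possible among the cells. Join each token to the neighbors of its cell.
Every cell receives at most $4h$ tokens, which gives (E1). It receives at
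least $h-1$ heavy tokens, so (E2) follows on applying the proposition to
the set of cells whose heavy tokens all lie in $A$. All degrees are
$O_K(1)$, so we can color the cells greedily with no token having two
neighbors of one color. Adding edges then gives (E3), and preserves (E1)
and (E2).

\subsection{Chords}

\textbf{Charts.} Consider three rigid flags at a site $\ell$. Their cells
are the level sets of three linear forms, any two of which are a basis.
After scaling by units, these forms are $w$, $u$ and $u+w$. We identify the
grid with the \emph{chart} $\{(u,w)\in\mathbb Z^2:0\le u,w<n_\ell\}$. The
\emph{partners} of a rigid flag are the next two rigid flags in a fixed
cyclic order at its site. Its chart is that of this triple, with its own
cells given by $w$.

The only partner of a flexible flag is the flag of slope $\infty$ at its
site. Its chart is $\{(u,w):K<u<w<p\}$, where $(u,w)$ stands for the grid
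point $(u+w,uw)$. This point lies on the cells $u$ and $w$ of the flag, and
on the cell $X=u+w$ of the partner. Points of the cell $c$ outside the chart
are \emph{exceptional}. They are the points with
\begin{equation}\label{eq:exceptional}
X\in\{c,c+1,\dots,c+K\}\cup\{2c\}\pmod p .
\end{equation}

A chart has two \emph{halves}, given by $u+w<n_\ell$ and $u+w\ge n_\ell$. A
\emph{chord} is a nonempty intersection of a half with a line
$bu+w=\gamma$, where $b\in\{4,5,6,7,8\}$ and $\gamma\in\mathbb Z$. Every
chord has at most $L$ points.

\textbf{Padding.} Mark four groups through each infinite site. For each
flag $(x,\ell)$, choose an infinite site $\ell^*$ which lies neither on $x$
nor on the group of a partner. Choose three marked groups through $\ell^*$
which avoid $\ell$. Their flags at $\ell^*$, together with $(x,\ell)$ and
its partners, are the flags \emph{associated} with $(x,\ell)$. The group of
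each associated flag contains exactly one of $\ell$ and $\ell^*$. A flag of
an unmarked group is associated with at most five flags.

We \emph{pad} a chord $A$ of $(x,\ell)$ by adding the points $(i,2L-2i)$,
for $1\le i\le L-|A|$, in the chart of the three chosen flags at $\ell^*$.

\begin{lemma}\label{lem:chords}
The following hold for every flag $(x,\ell)$.
\begin{enumerate}
\item A padded chord meets exactly $3L$ cells of associated flags, and it is
the only set of $L$ grid points which meets all these cells.
\item Let $c$ be a cell of $(x,\ell)$. Let $T$ be a set of $n_\ell$ points
of the grid which contains the exceptional points of $c$, if any, and meets
every chord that meets $c$. Then $T=c$.
\item The padded chords can be arranged in $O(1)$ sequences of length
$O(p)$ so that, in each sequence, the terms meeting a given cell of an
associated flag form $O(1)$ intervals.
\end{enumerate}
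\end{lemma}

\begin{proof}[Proof of \textup{(1)}]
Let $A$ be the part of the padded chord in one of its two grids, and let
$n$ be the order of that grid. Along $A$, the coordinate $u$ increases while
$w$ and $u+w$ decrease, and $A$ lies in one half. In a flexible chart we
also have $\max u<\min w$. Hence $A$ meets $3|A|$ cells.

No grid point lies on more than three cells of associated flags. So a set of
$L$ points meeting all $3L$ cells meets each once, and its part $B$ in this
grid consists of $|A|$ chart points. The sets $A$ and $B$ use the same
coordinate values and the same residues of $u+w$ modulo $n$. In particular,
$\sum(u+w)$ is the same for both. Since $0\le u+w<2n$ on $B$, and $A$ lies
in one half, the values of $u+w$ agree as integers. Comparing sums of
squares shows that $\sum uw$ is the same for $A$ and $B$.

In a rigid chart, $A$ is the unique minimizer of $\sum uw$, by the
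rearrangement inequality. In a flexible chart, $A$ and $B$ are perfect
matchings of the same set of integers, and any two pairs of $A$ are nested.
Here too $A$ is the unique minimizer, because
$v_1v_4+v_2v_3<v_1v_3+v_2v_4<v_1v_2+v_3v_4$ when $v_1<v_2<v_3<v_4$.
Thus $B=A$.

\emph{Proof of \textup{(2)}.} Fix $b$. The form $bu+w$ is injective on the
chart points of $c$. So the chords with this $b$ which meet $c$, together
with the exceptional points of $c$, are $n_\ell$ disjoint sets. The set $T$
consists of one point from each. Hence $bu+w$ takes the same values on the
chart points of $T$ as on those of $c$.

Every polynomial in $u,w$ of degree at most four is a sum of polynomials in
the five forms $bu+w$, by the Vandermonde determinant. It therefore has the
same sum over these two sets of chart points. Let $c_0$ be the index of
$c$. Apply this to $(w-c_0)^2$ in the rigid case and to
$(u-c_0)^2(w-c_0)^2$ in the flexible case. The sum is zero, so
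$T\subseteq c$.

\emph{Proof of \textup{(3)}.} Fix $b$ and a half, and let
$\gamma=\gamma_0+b(b^2-1)j$, where $\gamma_0$ is a fixed residue. The chord
consists of the points $(u,\gamma-bu)$ which satisfy $O(1)$ linear
inequalities. The coefficients of $u$ in them are $1$, $b$ or $b\pm1$, up to
sign. After rounding, each inequality compares $u$ with an affine function
of $j$ with integer coefficients. So the length of the chord is piecewise
linear in $j$ with $O(1)$ pieces, which settles the cells at $\ell^*$.

A cell at $\ell$ is a union of at most two sets on which $u$, $w$ or $u+w$
has a fixed integer value. Each such equation determines $u$ as an affine
function of $j$, which is an integer for all $j$ or for none. The
inequalities then confine $j$ to an interval.
\end{proof}

\subsection{Gadgets}

\textbf{Probes.} A \emph{tag} is an element $\beta\in\{1,\dots,10\}$. A
\emph{probe} is a new point with a label, and probes come in
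\emph{classes}. A class of \emph{cell probes} for a flag has one probe
labeled $(c,\beta)$ for each cell $c$ and each tag. A class of \emph{token
probes} for a group has one probe labeled $a$ for each token $a$. A class
of \emph{master probes} for a group has one probe labeled $(a,\beta)$ for
each token and each tag.

\textbf{Slots and clauses.} A \emph{gadget} consists of disjoint sets of new
points, called \emph{slots}, and subsets of their union, called
\emph{clauses}. A \emph{solution} consists of one point from each slot and
meets every clause. Any condition on $O(1)$ slots can be imposed by clauses:
for each forbidden choice, take the set of all other points of those slots.

A gadget uses some classes of probes, and each of these probes has its own
slot. The other points of such a slot are \emph{fillers}. Points which are
not probes belong to one gadget only.

A \emph{dial} with $m$ positions has slots $\theta_0=\{\theta_0^1\}$,
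$\theta_m=\{\theta_m^0\}$ and $\theta_i=\{\theta_i^0,\theta_i^1\}$ for
$0<i<m$. We require that the chosen superscripts never increase. The dial is
in position $i$ when $\theta_{i-1}^1$ and $\theta_i^0$ are chosen. Position
$i$ \emph{controls} a point $z_i$ in the slot of a probe. This means that we
require $z_i$ to be chosen exactly when the dial is in position $i$, and
that we include the clause
\begin{equation}\label{eq:dial}
\{\theta_{i-1}^0,\theta_i^1,z_i\},
\end{equation}
with nonexistent points left out.

\textbf{Sweeps.} Let $U_1,\dots,U_N$ be sets of $r$ probes each, such that
for every probe $z$ the set $\{j:z\in U_j\}$ consists of $O(1)$ maximal
intervals. The \emph{sweep} through this sequence is the following gadget.
The slot of $z$ has one filler for each interval of $z$. Since every $j$
lies in exactly $r$ intervals, the intervals can be arranged in $r$ chains,
each partitioning $\{1,\dots,N\}$. Each chain gets a dial, whose positions
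are its intervals and control their fillers.

Label each inner slot $\theta_i$ of a dial by the right end of the $i$th
interval of its chain, and list all these slots in order of label. Require
the superscripts in consecutive slots of the list to be nonincreasing, and
equal when the labels are equal. The sweep then has at most $N$ solutions,
and the sets of probes which they omit are exactly $U_1,\dots,U_N$.

\begin{lemma}\label{lem:sweep}
Suppose a set of points of a sweep meets every slot and clause, and its size
exceeds the number of slots by $\xi$. Then it omits at least $r-\xi$ probes.
\end{lemma}

\begin{proof}
Consider a dial. Either the set contains both points of one of its slots,
or by \eqref{eq:dial} it contains a filler controlled by this dial. A slot
of a probe which contains $i\ge1$ of these fillers contributes at least $i$
to $\xi$, or else contributes at least $i-1$ and has its probe omitted.
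\end{proof}

\textbf{The gadgets we use.} Each gadget has a \emph{length} $\lambda$. The
gadgets come in \emph{batches}, and each batch has two \emph{special sites}.

For each group $x$, one batch consists of the \emph{master gadget} of $x$.
This uses a new class of master probes and sweeps through the sets
$\{(a,1),\dots,(a,10)\}$, one for each token $a$ of $x$. It has
$\lambda=1$. Its special sites are any two finite sites of $x$.

For each flag $(x,\ell)$ there is a batch with special sites $\ell$ and
$\ell^*$. It has one new class of cell probes for each associated flag, and
consists of the following gadgets.
\begin{enumerate}
\item A \emph{chord gadget} for each sequence in
Lemma~\ref{lem:chords}(3). This uses all these classes. It is the sweep in
which $U_j$ consists of the $30L$ probes of the cells met by the $j$th
padded chord. It has $\lambda=L$.
\item An \emph{exception gadget}, if $(x,\ell)$ is flexible. It consists of
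two sweeps, which run in the natural order through the cells $c$ of the flag
and the cells $X$ of its partner, ten probes at a time. Using one dial from
each sweep, we require \eqref{eq:exceptional}. For each $c$ this is a
condition on $O(1)$ inner slots. It has $\lambda=1$.
\item A \emph{link gadget} for each of the classes of cell probes. It sweeps
through a new class of token probes of the same group, one at a time. For
each color and each tag it also has a dial, whose positions are the cells of
that color and control the cell probes themselves. Each cell probe has one
filler. It has $\lambda=0$.
\end{enumerate}

A batch contains $O(1)$ gadgets, each with $O(hp)$ slots and clauses. Each
slot or clause has $O(1)$ points and at most one probe, and each point lies
in $O(1)$ clauses. The \emph{residual groups} of a gadget are those whose
probes it uses. Each of them contains a special site. Groups containing
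neither special site are \emph{outer}, and so are their tokens.

\subsection{Bundles and sentinels}

A \emph{draw} from a pool of tokens is a uniformly random choice of disjoint
subsets of prescribed sizes, called \emph{bundles}. Each bundle is attached
to certain points, which then \emph{carry} its tokens. To \emph{spread} a
set of tokens over a set of points, we make one draw from its heavy tokens
and one from its light tokens, skipping empty pools. Each draw splits its
pool as evenly as possible into one bundle per point.

\textbf{Step 1.} For each batch, draw from the heavy outer tokens one
\emph{reserved} bundle of size $D$ for every slot and every clause in the
batch. Attach it to all points of that slot or clause.

\textbf{Step 2.} Give each gadget a \emph{frame} of new points, so that it
has $k-q-\lambda$ slots and frame points in total. Split the frame into two
nearly equal parts. Then spread
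\begin{enumerate}
\item the unreserved outer tokens over the frame;
\item the tokens reserved for the other gadgets of the batch over the frame;
\item the tokens of the nonresidual groups through the first special site
over the first part;
\item the tokens of the remaining nonresidual groups through the second
special site over the second part.
\end{enumerate}
A solution together with the frame now carries all tokens of all
nonresidual groups.

\textbf{Step 3.} Consider the points of a gadget and its frame which are not
probes. Divide them greedily into $O(K)$ \emph{pieces} of size at most $p$,
so that no two points of a piece share a bundle, and each piece lies inside
the first part of the frame or is disjoint from it. Each class of probes is
also a piece. No token is carried by two points of one piece.

Each piece will be extended to its own \emph{sentinel}, which has the same
special sites. The pieces of a master gadget, other than its class of
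probes, also get a \emph{free site}. This is the second special site for
pieces in the first part of the frame, and the first special site otherwise.
Such a piece carries no token of a group through its free site.

So far each site is the free site of $O(K^2)$ sentinels, and $O(K^4)$
sentinels have no free site. We equalize by adding sentinels with empty
pieces, until every finite site is the free site of exactly $K^4$ sentinels
and there are $J+K^5$ sentinels in all. An added sentinel has any two
special sites, including its free site if it has one.

A sentinel consists of its piece, a horizontal line of the grid at its free
site if it has one, and a \emph{frame} of new points which brings its size
to $k-q$. Different sentinels use different lines, so the sentinels are
disjoint. Call a token \emph{open} for a sentinel if the piece does not
carry it, and its group neither contains the free site nor has probes in
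the piece. Spread the open light outer tokens over the whole sentinel. Then
spread the other open tokens over its frame.

\medskip
We record what is needed about sizes. All pools and bundles have
deterministic sizes. Every frame has $(1-O(1/h))k$ points, and every pool
$R$ has at least $k$ tokens. Hence its bundles have size $O(|R|/k)=O(D)$.
Every point has $O(1)$ bundles. There are at most $K^7k$ bundles, and at
most $K^7k$ points outside the grids. Grid points carry no heavy tokens. The
heavy bundles from Step~2(1) and Step~3 are called \emph{main}. Heavy bundles
which are neither main nor reserved have size $O(K)$.

\subsection{The family $\HH$}

Choose a group $x$, a token $a$ of $x$, a tag $\beta$, and a neighbor
$c_\ell$ of $a$ at each site $\ell\in x$. The corresponding \emph{basic set}
consists of
\begin{itemize}
\item the points of the cells $c_\ell$;
\item all probes labeled $a$, $(a,\beta)$ or $(c_\ell,\beta)$;
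\item all points which carry $a$.
\end{itemize}
Let $\HH$ be the family of basic sets, and let $\cS$ be the family of its
covers of size $k-q$.

A sentinel is \emph{charged} to a line $x$ if it has no free site on $x$.
Exactly $J$ sentinels are charged to each group, and all $J+K^5$ are charged
to $x_\infty$. Every probe and every point carrying a token lies in a
sentinel. By Step~3, a basic set of $x$ therefore consists of its cells and
exactly one point of each sentinel charged to $x$. So it has $k$ points.
Basic sets of different groups meet at the common site of these groups, and
basic sets of one group meet at the site of its flexible flag. Thus $\HH$ is
an intersecting family of $k$-element sets.

Every sentinel belongs to $\cS$. So does the union of the frame of a gadget
with any of the following sets, since these deal with the residual groups.
\begin{enumerate}[label=\textup{(S\arabic*)}]
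\item The solution of a master gadget for the token $a$, together with any
one point which carries $a$ or is a token probe labeled $a$.
\item The solution of a link gadget which omits the token probe $a$ and
contains the cell probes of the neighbors of $a$.
\item A solution of a chord gadget, together with its padded chord.
\item A solution of an exception gadget, together with the corresponding
exceptional point.
\end{enumerate}
We note one more consequence of Steps 1--3:
\begin{equation}\label{eq:residual}
\text{no point of a gadget or its frame carries a token of a residual
group.}
\end{equation}

\section{Analysis of the random choices}\label{sec:random}

\begin{lemma}\label{lem:random}
With positive probability, all of the following hold.
\begin{enumerate}
\item For any $t$ bundles, the number of tokens in at least two of them is
$O(tK^{1/4}+Dt^2/k)$.
\item For any set $Y$ of groups, any $t$ bundles contain
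$O((t+p)K^{1/4}+Dt|Y|/K^2)$ tokens of groups in $Y$.
\item Let $Y$ be a nonempty set of groups. Let $P$ be a set of at most
$3|Y|p/K$ points outside the grids which omits at least $\epsilon k$ points
of every frame. Then more than $|Y|p$ heavy tokens of groups in $Y$ are
carried by no point of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of \textup{(1)}]
We show that each part fails with probability $o(1)$ as $k\to\infty$.
Consider a draw from $R$ with bundles of size at most $B$. The probability
that $m$ given tokens fall into given bundles is at most
$B^m/(|R|(|R|-1)\cdots(|R|-m+1))\le(eB/|R|)^m$. Exposing the draws in order,
we see that any $m$ prescribed incidences between tokens and bundles occur
with probability at most $(O(1)/k)^m$.

There are $O(Dk)$ tokens. So for $t$ given bundles, the probability that $m$
tokens each lie in two of them is at most $(e\mu/m)^m$, where
$\mu=O(Dt^2/k)$. Take $m=\lceil tK^{1/4}+e^2\mu\rceil$. Then
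$e\mu/m\le\min\{1/e,K^2t/k\}$. There are at most $(K^8k/t)^t$ choices for
the bundles. If $t\ge k/K^4$, the total failure probability is at most
$K^{12t}e^{-tK^{1/4}}\le e^{-t}$. If $t<k/K^4$, it is at most
$(k/t)^{3t}(t/k)^{m/2}\le(t/k)^t$. The sum over $t\ge1$ is $o(1)$.

\emph{Proof of \textup{(2)}.} Now the same bound $(e\mu/m)^m$ holds with
$\mu=O(|Y|hp\,t/k)=O(Dt|Y|/K^2)$. Take
$m=\lceil(t+p)K^{1/4}+e^2\mu\rceil$, so that the probability is at most
$e^{-m}$. There are at most $(K^8k/t)^t\le K^{10t}e^p$ choices for the
bundles and $O_K(1)$ choices for $Y$, so the union bound applies.

\emph{Proof of \textup{(3)}.} Fix $Y$ and $P$, and list the draws of main or
reserved bundles in order. Let $\phi_i$ be the proportion of the $i$th pool
which goes into bundles attached to $P$. These numbers are deterministic,
and $\sum\phi_i=O(|P|/k)=O(1)$. Also $\phi_i\le1-\epsilon/2$: this follows
from the hypothesis on frames for main bundles, and $\phi_i=O(1/h)$ for
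reserved bundles. Hence $\prod(1-\phi_i)\ge\kappa$, where $\kappa>0$ depends
only on $\epsilon$.

Let $N=|Y|hp$, and let $Z$ count the heavy tokens of groups in $Y$ which lie
in none of these bundles attached to $P$. Apply
Proposition~\ref{prop:hoeffding} to each draw, conditionally on the earlier
ones, starting from the last. Tokens outside the current pool only decrease
the expectation. This gives $\mathbb E(2^{-Z})\le(1-\kappa/2)^N$, and so
\[ \mathbb P(Z\le\kappa N/4)\le e^{-\kappa N/4}. \]
There are only $\exp(O(|Y|p(\log K)/K))$ choices for $P$. So we may assume
that $Z>\kappa N/4$ for all $Y$ and $P$. The other heavy bundles attached to
$P$ contain $O(K|P|)=O(|Y|p)$ tokens. Since $h$ is large in terms of
$\kappa$, this proves (3).
\end{proof}

From now on we fix an outcome with these properties.

\section{Analysis of covers}\label{sec:covers}

In this section $T$ is a cover of $\HH$ with $|T|\le k$.

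Fix a tag $\beta$, which is $1$ unless stated otherwise. A point \emph{hits}
a cell $c$ if it lies on $c$ or is a probe labeled $(c,\beta)$. It
\emph{holds} a token $a$ if it carries $a$ or is a probe labeled $a$ or
$(a,\beta)$. A token is \emph{enclosed} at a site of its group if $T$ hits
all its neighbors there. By the definition of a basic set,
\begin{equation}\label{eq:held}
\text{every token is held by a point of $T$ or is enclosed at some site.}
\end{equation}
A group is \emph{full} if, at one of its sites, $T$ hits more than a
proportion $1-\eta$ of its cells.

\begin{lemma}\label{lem:unhit}
Fix a flag $(y,\ell)$ and any tag. Suppose that at most $f\le p/3$ points of
$T$ hold a heavy token of $y$ or hit a cell of $y$ at another site. Then $T$
hits all but at most $K^2\eta f$ cells of $(y,\ell)$.
\end{lemma}

\begin{proof}
Let $A$ be the set of heavy tokens of $y$ which are held, or enclosed at a
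site other than $\ell$. At most $2f$ cells of $y$ are hit at those sites, so
(E1) gives at most $2\eta f$ tokens of the second kind. Hence $|A|=O(Df)$.
Lemma~\ref{lem:random}(2) also gives $|A|=O(K^{1/4}p)\le hp/2$. By
\eqref{eq:held}, a cell of $(y,\ell)$ which is not hit has all its heavy
neighbors in $A$. Now apply (E2).
\end{proof}

\subsection{Two kinds of cover}

\begin{lemma}\label{lem:dichotomy}
One of the following holds.
\begin{enumerate}
\item There is a line $x$ of $\mathrm{PG}(2,K)$ such that all but at most
$K^4\eta p$ points of $T$ lie in the grids on $x$.
\item $T$ omits fewer than $\epsilon k$ points of some frame.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_\ell$ be the part of $T$ in the grid at $\ell$, and put
$\tau_\ell=\min\{1,|T_\ell|/p\}$. Let $\Lambda$ consist of $K+1$ sites with
the largest values of $\tau_\ell$, and put
$\rho=\sum_{\ell\in\Lambda}(1-\tau_\ell)$. At most $(\rho+\eta)p$ points of
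$T$ lie outside the grids of $\Lambda$.

For a group $y$, let $\delta_y=1-\max_{\ell\in y}\tau_\ell$. Any $j$ sites
lie on at most $1+jK$ lines. So for $j\le K+1$, at least $(K-1)(K+1-j)$
groups avoid them. Apply this to the sites with $1-\tau_\ell\le v$, and
integrate over $v\in[0,1]$. This gives
\[ \sum_y\delta_y\ge(K-1)\rho. \]

Let $\pi_yp$ be the number of cell probes of $y$ in $T$. If $y$ is full at a
rigid flag, then $\delta_y\le\pi_y+2\eta$. If it is full at its flexible flag
$(y,\ell)$, then $2\tau_\ell+\pi_y\ge1-2\eta$, and so
$\delta_y\le1-\tau_\ell\le\tau_\ell+\pi_y+2\eta$. We use the first of these
two bounds when $\ell\in\Lambda$ and the second otherwise. Each site has at
most two flexible flags, so the full groups contribute at most
$4\rho+K^3\eta$ to $\sum\delta_y$. The set $Y$ of groups which are not full
therefore satisfies
\begin{equation}\label{eq:Y}
|Y|\ge(K-5)\rho-K^3\eta .
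\end{equation}

Suppose $Y=\varnothing$. Then $\rho+\eta\le K^4\eta$, so no group is full at
a site outside $\Lambda$. Hence $\Lambda$ meets every group. A set of $K+1$
sites which is not a line meets at most $(K+1)+K+(K-1)^2$ lines, as one sees
by listing three noncollinear sites first. This is less than $K^2+K$. So
$\Lambda$ is a line, and (1) holds.

Suppose $Y\ne\varnothing$. By \eqref{eq:Y}, the set $P$ of points of $T$
outside all grids has size at most $3|Y|p/K$. By \eqref{eq:held} and (E1),
the number of heavy tokens of groups in $Y$ not carried by $P$ is at most
$|P|+2(K+1)\eta p|Y|<|Y|p$. Lemma~\ref{lem:random}(3) now gives (2).
\end{proof}

\subsection{Covers close to a line}

\begin{lemma}\label{lem:line}
In case \textup{(1)} of Lemma~\ref{lem:dichotomy} we have $|T|\ge k-J$. If
$T$ also meets every sentinel, then $x$ is a group, and $T$ consists of
$n_\ell$ points of the grid at each $\ell\in x$ and one point of each
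sentinel charged to $x$.
\end{lemma}

\begin{proof}
Let $f$ be the number of points of $T$ outside the grids on $x$. For
$\ell\in x$ put $d_\ell=\max\{0,n_\ell-|T_\ell|\}$, and let $d=\sum d_\ell$.
Then
\begin{equation}\label{eq:line}
|T|\ge k-J-d+f .
\end{equation}
For each $\ell\in x$ choose a rigid flag $(y,\ell)$ with $y\ne x$ unmarked.
At least $d_\ell$ of its cells contain no point of $T$. By
Lemma~\ref{lem:unhit}, applied to each tag, $T$ contains at least
\begin{equation}\label{eq:probes}
10\bigl(d_\ell-\lfloor K^2\eta f\rfloor\bigr)
\end{equation}
cell probes of this flag. Summing over $\ell$ gives $d\le f/2$. By
\eqref{eq:line}, it follows that $|T|\ge k-J$ and $f\le2J$. In particular,
the floor in \eqref{eq:probes} is zero.

Now suppose that $T$ meets every sentinel. The sentinels charged to $x$
avoid the grids on $x$. The probes of each chosen flag lie in at most five
of these sentinels, and different flags have different sentinels. Hence
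\[ f\ge J+\sum_{\ell\in x}\max\{0,10d_\ell-5\}\ge J+5d, \]
and the first inequality is strict if $x=x_\infty$. On the other hand,
\eqref{eq:line} gives $f\le J+d$. So $x$ is a group, $d=0$, $f=J$, and
equality holds in \eqref{eq:line}.
\end{proof}

\subsection{Covers close to a frame}

\begin{lemma}\label{lem:frame}
In case \textup{(2)} of Lemma~\ref{lem:dichotomy}, the following hold.
\begin{enumerate}
\item $T$ is disjoint from some sentinel.
\item $|T|\ge k-q$, and only $O_K(k)$ such covers have size $k-q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frame belongs to a gadget or to a sentinel. For a gadget, call the
points of its slots and frame \emph{native}, and call the grid points at its
special sites \emph{local}. Its \emph{requirements} are its slots, its
clauses and its single frame points. For a sentinel, call its own points
native, call no point local, and put $\lambda=0$. Its requirements are its
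single points. In both cases all other points are \emph{foreign}.

Each requirement has a \emph{private bundle} of at least $D/2$ outer tokens.
For a gadget this is its reserved or main bundle. For a sentinel it is the
light bundle from the first spreading in Step~3. The private bundles are
disjoint. No native point outside a requirement carries a token of its
private bundle, and neither does any local point. For gadgets, this uses the
fact that Step~3 gives only light tokens to their points and to grid points.
Moreover, only foreign points hit cells of outer groups or are probes of
outer groups.

\textbf{Missed requirements.} Suppose $T$ has $\sigma$ local points and $f$
foreign points, and misses $d$ requirements. Since $1/h\le\epsilon$, we have
$d+f=O(\epsilon k)$. The private bundles of the missed requirements contain
at least $Dd/2$ tokens. By \eqref{eq:held}, each of them is of one of the
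following kinds.
\begin{itemize}
\item It is carried by a foreign point of $T$. These tokens are counted by
Lemma~\ref{lem:random}(1) with $t=O(d+f)$.
\item It is held through the label of a foreign probe of $T$. There are at
most $f$ such tokens.
\item It is enclosed, and its group is not full. A point hits at most $K+3$
cells, so (E1) gives at most $(K+3)\eta f$ such tokens.
\item Its group is full. There are $O(Kf/p)$ full outer groups, and none
unless $f\ge p/3$. These tokens are counted by Lemma~\ref{lem:random}(2)
with $t=d$.
\end{itemize}
Adding these bounds and dividing by $D$, we obtain
\begin{equation}\label{eq:missed}
d=O\Bigl((d+f)\Bigl(K^{-5/4}+\frac{d+f}k\Bigr)\Bigr).
\end{equation}
As $\epsilon$ is small, this implies $d\le f/100$.

Take the native points of $T$ and add one point of each missed requirement.
The resulting set $T^+$ meets every requirement, so it has size
$k-q-\lambda+\xi$ for some $\xi\ge0$. Thus
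\begin{equation}\label{eq:size}
|T|-(k-q)\ge\xi+\sigma+f-d-\lambda .
\end{equation}

\textbf{Chord gadgets.} Let $f_1$ be the number of foreign probes in $T$.
Suppose for the moment that $\lambda=L$. Then \eqref{eq:size} gives
$f\le p/3$. Each residual group contains only one special site. By this and
\eqref{eq:residual}, Lemma~\ref{lem:unhit} applies to each associated flag
with this value of $f$.

By Lemma~\ref{lem:sweep}, at least $30L-\xi$ native probes $(c,\beta)$ are
absent from $T^+$, and hence from $T$. For all but $60K^2\eta f$ of them, $T$
hits $c$ for the tag $\beta$. It does so with a local point or a foreign
probe. Therefore
\[ 30L-\xi\le30\sigma+f_1+60K^2\eta f. \]
Substituting in \eqref{eq:size} gives
\begin{equation}\label{eq:chordsize}
|T|-(k-q)\ge\frac\xi2+f-\frac{f_1}2-d-2K^2\eta f\ge\frac{\xi+f}3 .
\end{equation}

\emph{Proof of \textup{(1)}.} We use \eqref{eq:size} if $\lambda\le1$ and
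\eqref{eq:chordsize} if $\lambda=L$. In both cases $|T|\le k$ gives
$f=O(q)$, and then $f-f_1\le q+d+1$. Since $k$ is large, \eqref{eq:missed}
now gives $d=O(K^{-5/4}q)=O(K^{19/4})$. The native points lie in $O(K)$
sentinels, the local points in at most $2K^4$, and all probes in $O(K^3)$.
So the number of sentinels met by $T$ is at most
\[ f-f_1+O(K^4)\le J+O(K^{19/4})<J+K^5 . \]

\emph{Proof of \textup{(2)}.} Suppose $|T|\le k-q$. There are $O_K(1)$
frames, so we may consider one frame.

If $\lambda=0$, then \eqref{eq:size} gives $\xi=\sigma=f=d=0$. So $T$ is a
sentinel, or consists of the frame and a solution of a link gadget. In the
latter case it omits one token probe $a$. By \eqref{eq:residual} it contains
the cell probes of all neighbors of $a$, and so by (E3) it is determined
by~$a$.

If $\lambda=L$, then \eqref{eq:chordsize} gives $\xi=f=d=0$. So $T$ consists
of the frame, a solution, and at most $L$ local points. These must meet all
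$3L$ cells whose probes are omitted. By Lemma~\ref{lem:chords}(1), they form
the padded chord.

If $\lambda=1$, then \eqref{eq:size} gives $d=0$ and $\xi+\sigma+f\le1$. By
Lemma~\ref{lem:sweep}, $T$ omits a native probe. The basic sets containing
this probe have no other native point, so $\sigma+f=1$ and $\xi=0$. Thus $T$
consists of the frame, one of $O(Kp)$ solutions, and one more point $z$. For
a master gadget, $z$ lies in all basic sets with a given token. No grid
point lies on three cells of a flag, so by (E3) there are at most $J$
choices for $z$. For an exception gadget, $z$ lies in two given basic sets,
one of the flexible flag's group and one of its partner's. These have at
most $2J+1$ common points.

In each case $|T|=k-q$, and there are $O_K(k)$ possibilities for $T$.
\end{proof}

\section{Completing the proof}\label{sec:complete}

\begin{lemma}\label{lem:rigid}
Every cover of $\HH\cup\cS$ has at least $k$ points, and $O_K(k)$ covers
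have exactly $k$ points.
\end{lemma}

\begin{proof}
Let $T$ be such a cover with $|T|\le k$. It meets every sentinel. By
Lemmas~\ref{lem:dichotomy}, \ref{lem:line} and~\ref{lem:frame}(1), there is
a group $x$ such that $T$ consists of $n_\ell$ points of the grid at each
$\ell\in x$ and one point of each sentinel charged to $x$. In particular
$|T|=k$. We determine these points in three steps.

\textbf{The token.} Apart from its probes, the points of the master gadget
of $x$ and of its frame lie in sentinels with a free site on $x$. So they
are not in $T$. If $T$ had no master probe of $x$, then the sets (S1) would
force it to contain a whole class of token probes, which is impossible.
Hence $T$ has exactly one master probe of $x$, say $(a,\beta)$.

The sets (S1) for the token $a$ omit this probe. So $T$ contains every point
carrying $a$ and every token probe labeled $a$. This determines the point of
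$T$ in each sentinel charged to $x$, except for the sentinels whose piece is
a class of cell probes of $x$. Together with \eqref{eq:residual}, it has the
following consequence. If $x$ is a residual group of a gadget, then the only
points of that gadget and its frame which can lie in $T$ are probes of $x$.

\textbf{The cells.} Consider a class of cell probes of $x$, and the set (S2)
for its link gadget and the token $a$. The only token probe of this gadget
in $T$ is labeled $a$, and this set omits it. So $T$ contains a probe of the
class whose cell is a neighbor of $a$. By (E3), there are now $O_K(k)$
possibilities for $x$ and for the part of $T$ outside the grids on $x$.

\textbf{The grids.} Let $\ell\in x$. The batch of $(x,\ell)$ has one class
of cell probes of $x$. Let $c$ be the cell of the unique probe of $T$ in
this class. If a chord meets $c$, then its set (S3) omits this probe. Also
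$T$ has no point in the grid at $\ell^*$, since $\ell^*\notin x$ and
sentinels avoid the grids at infinite sites. So $T$ meets the chord itself.
In the same way, the sets (S4) show that $T$ contains every exceptional
point of $c$. By Lemma~\ref{lem:chords}(2), we conclude that $T_\ell=c$.

Thus $T$ is determined by $x$ and its part outside the grids on $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Let $k$ be large. Since $k-J>k-q$, Lemmas~\ref{lem:dichotomy},
\ref{lem:line} and~\ref{lem:frame}(2) show that $\HH$ has no cover of size
less than $k-q$, and that $|\cS|=O_K(k)$. This is the first hypothesis of
Lemma~\ref{lem:completion}, and Lemma~\ref{lem:rigid} is the second. As $K$
and $q$ are bounded by absolute constants, we obtain $m(k)=O(k)$. For the
finitely many remaining values of $k$, we use the family of all $k$-element
subsets of a $(2k-1)$-element set.
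\end{proof}

\section*{Concluding Remarks}

$\bullet$ The constant in Theorem~\ref{thm:main} is enormous, and we have
not tried to reduce it. We do not know whether $m(k)/k$ converges.

$\bullet$ The family of Lemma~\ref{lem:completion} has $O(k)$ members and
$O(k)$ minimum covers, all of size $k$. Some of its points lie in a positive
proportion of its members. It would be interesting to know whether there are
maximal intersecting families of linear size in which every point has
bounded degree.

\end{document}
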